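\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\newtheorem{Exa}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Long time existence of the flow of symmetric CMC surfaces]{Long time existence of the flow of symmetric CMC surfaces in the $3$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heller, Heller and Schmitt introduced a flow which deforms CMC tori in the $3$-sphere towards symmetric CMC surfaces of higher genus, and proved its short time existence. We prove that, as a flow of surfaces, it has an embedded solution for all times and for every rectangular conformal type. For every genus $g\geq2$ this yields a real analytic family of closed embedded CMC surfaces joining the Lawson surface $\xi_{g,1}$ to a doubly covered great sphere. This was conjectured by Heller, Heller and Traizet, who proved it for large $g$. We obtain complete families through the nine Karcher--Pinkall--Sterling surfaces as well. All these surfaces minimize the Willmore energy among symmetric surfaces of their conformal type, and $\xi_{g,1}$ is determined by its genus and its reflection symmetries. The second of the two flows starting at a Delaunay torus does not in general exist for all times.
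\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Closed embedded surfaces of constant mean curvature (CMC) in the round $3$-sphere are well understood up to genus one. The spheres are round, and the tori are rotational by the theorems of Brendle \cite{Br} and of Andrews and Li \cite{AL}. In higher genus the basic examples are minimal: Lawson's surfaces \cite{L}, among them the surface $\xi_{g,1}$ of genus $g$, and the nine surfaces of Karcher, Pinkall and Sterling \cite{KPS}. It is natural to ask how far these can be deformed through CMC surfaces.

Heller, Heller and Schmitt \cite{HHS} approached this question by a flow on spectral data. The flow starts at a CMC torus of rectangular conformal type, keeps the modulus $\tau$ fixed, and creates four cone points of angle $2\pi-4\pi\rho$, where $\rho\in[0,\frac12)$ is the time. If it reaches $\rho=\frac{g-1}{2g+2}$, it produces a closed immersed surface of genus $g$. Their main results \cite[Theorems 4.1 and 4.2]{HHS} give one flow from each homogeneous torus with $1\le\tau<\sqrt3$ and two flows from each $2$-lobed Delaunay torus, where $\tau>\sqrt3$. These results hold only for small $\rho$, where the closed surfaces are branched. Long time existence and embeddedness were supported by experiments \cite{HS,HHS2}; see \cite{BHS} for experiments with other symmetry groups. Later Heller, Heller and Traizet \cite{HHT}, and the same authors with Charlton \cite{CHHT}, worked from the other end $\rho=\frac12$. For all sufficiently large $g$ they obtained a complete family of embedded CMC surfaces from $\xi_{g,1}$ to a doubly covered great sphere. In \cite{HHT} it is conjectured that this family exists for every genus and minimizes the Willmore energy in each of its conformal classes, and a similar construction for the surfaces of \cite{KPS} is proposed. The results that reach small genus \cite{HH,CHHT} concern the minimal surfaces only.

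In this paper we prove the following.
\begin{enumerate}
\item For every modulus $\tau$, including the bifurcation value $\sqrt3$, the flow has a solution for all $\rho\in[0,\frac12)$, and its fundamental piece is embedded (Theorem \ref{main}). For $\tau>\sqrt3$ this is the flow which creates the cone points on the bulges of the Delaunay torus. The flow from the necks stops after a short time if $\tau$ is close to $\sqrt3$ (Theorem \ref{neck}).
\item The complete embedded family through $\xi_{g,1}$ exists for every $g\ge2$. It is real analytic, and its Willmore energy increases strictly from $\Area(\xi_{g,1})$ to $8\pi$ (Theorem \ref{lawson}). Each Karcher--Pinkall--Sterling surface lies in a complete embedded family joining two configurations of touching spheres (Theorem \ref{kps}).
\item Each of these surfaces is the unique minimizer of the Willmore energy among the symmetric surfaces of its conformal type (Theorem \ref{minimizing}). Moreover, $\xi_{g,1}$ is the only embedded minimal surface, and the only Willmore minimizer, among the embedded surfaces of genus $g$ invariant under its reflection group of order $8(g+1)$ (Theorem \ref{lawson}).
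\end{enumerate}
The uniqueness in (3) was anticipated by Kapouleas and Wiygul \cite{KW2} and is recorded as open by Karpukhin and Schulz \cite{KS}. The earlier characterizations \cite{KW2,KLW,EP} use symmetry groups containing half-turns which exchange the two sides of the surface. We do not prove the minimizing property for competitors without symmetry.

We work with the surfaces themselves and not with spectral data. The Gauss map $f\wedge N$ of a CMC surface is a harmonic map into the unit sphere of $\Lambda^2\R^4$. We show that for our surfaces it lies in a convex cone, that of the bivectors with nonnegative Pl\"ucker coordinates. A Perron--Frobenius argument then shows that it minimizes energy, which gives the compactness and non-degeneracy needed for a continuity method. A comparison principle for the sinh-Gordon equation takes care of the closing conditions, and embeddedness follows from the signs of the Pl\"ucker coordinates.

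Several ingredients have precedents. Maps to spheres by lowest eigenfunctions are used in symmetric settings in \cite{CS,KKMS}, and the signs of Killing Jacobi fields on pieces of $\xi_{g,1}$ in \cite{KW1}. The cone argument is of Beurling--Deny type, see \cite{Ou}. The comparison of Willmore energy with the area of parallel surfaces is due to Ros \cite{Ros}. Our use of it is a nonlinear version of the comparison between area and energy in \cite{EM}, which is applied to $\xi_{g,1}$ in \cite{KS}.

Section \ref{s1} introduces the fundamental pieces and their Gauss maps. Section \ref{s2} studies the positive Gauss maps, and Section \ref{s3} recovers embedded surfaces from them. The flow is constructed in Section \ref{s4}, and the closed surfaces are treated in Section \ref{s5}.

\section{CMC quadrilaterals and their Gauss maps}\label{s1}

\subsection{Quadrilaterals in a tetrahedron}
Let $\alpha,\theta,\beta\in(0,\frac\pi2]$ satisfy $\cos\theta<\sin\alpha\sin\beta$. This is the condition for the existence of a positively oriented basis of unit vectors $n_1,\dots,n_4\in\R^4$ for which the numbers $c_{ij}=-\ip{n_i}{n_j}$, $i\ne j$, are
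\[c_{12}=\cos\alpha,\quad c_{23}=\cos\theta,\quad c_{34}=\cos\beta,\quad c_{13}=c_{14}=c_{24}=0.\]
The triples $c=(c_{12},c_{23},c_{34})$ form a convex set $\cC$. Let $\cC_+\subset\cC$ be the subset where $\theta<\frac\pi2$. We choose the $n_i$ analytically in $c$, denote the dual basis by $b_i$, and write $v_i=\ip v{n_i}$ and $\hat v=v/|v|$. The tetrahedron
\[T=\{v\in S^3\mid v_1,\dots,v_4\ge0\}\]
has faces $F_i=T\cap n_i^\perp$ and vertices $\hat b_i$.

For $\tau>0$ let $R=[0,1]\times[0,\tau]$, with coordinate $w=x+iy$, $r=|w|$, and $R^*=R\setminus\{0\}$. Its edges are labelled
\[e_1=\{x=1\},\quad e_2=\{x=0\},\quad e_3=\{y=0\},\quad e_4=\{y=\tau\}.\]
Maps with different $\tau$ are compared by rescaling $R$ to the unit square.

\begin{Def}
A \emph{CMC quadrilateral} with data $(c,\tau)$ is a conformal CMC immersion $f\colon R^*\to S^3$, with unit normal $N$ of finite Dirichlet energy and metric $e^{2\sigma}|dw|^2$, such that $f$ and $N$ are orthogonal to $n_i$ along $e_i$ and $\sigma+(1-\frac{2\theta}\pi)\log r$ is bounded. A family of CMC quadrilaterals is \emph{continuous} if $(f,N)$ varies continuously in $H^1$.
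\end{Def}

Thus $f$ meets the four great spheres $n_i^\perp$ orthogonally, and has the angle $\theta$ at $0$ and right angles at the other corners. Exchanging $x$ with $y$, $n_i$ with $n_{5-i}$ and $N$ with $-N$ gives a symmetry
\begin{equation}\label{swap}
(\alpha,\theta,\beta,\tau)\longleftrightarrow(\beta,\theta,\alpha,1/\tau)
\end{equation}
of all the constructions below.

\begin{Rem}\label{flowdef}
The surfaces of \cite{HHS} correspond to $\alpha=\beta=\frac\pi2$ and $\theta=\pi(\frac12-\rho)$. The torus used there consists of sixteen copies of $R$, and the cone angle is $4\theta$. By a \emph{solution of the flow} we mean a continuous family of CMC quadrilaterals with these angles and fixed $\tau$, parametrized by $\rho$. We make no statement about the spectral curves along the flow.
\end{Rem}

\subsection{The Gauss map}
The Grassmannian of oriented planes is
\[\Gr=\{\omega\in\Lambda^2\R^4\mid |\omega|=1,\ \ip\omega{*\omega}=0\}.\]
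The maps $\nu_\pm=(\omega\pm*\omega)/\sqrt2$ identify it with a product $S^2_+\times S^2_-$. For a positive orthonormal basis $\epsilon_1,\dots,\epsilon_4$ we orient $S^2_\pm$ at $\omega=\epsilon_1\wedge\epsilon_2$ by the pair $(\epsilon_2\wedge\epsilon_3\pm\epsilon_1\wedge\epsilon_4,\ \epsilon_2\wedge\epsilon_4\mp\epsilon_1\wedge\epsilon_3)$. A reflection of $\R^4$ then exchanges the two spheres and reverses these orientations.

For a map $\nu$ into an oriented unit sphere let $\phi=\ip{\nu_w}{\nu_w}$, and define $A,B\ge0$ by requiring that $|\nabla\nu|^2=2(A+B)$ and that $A-B$ is the Jacobian. Then $AB=|\phi|^2$. If $\nu$ is harmonic, $\phi$ is holomorphic and, where $A\neq0$,
\begin{equation}\label{bochner}
\Delta\log A=2(B-A),
\end{equation}
see \cite{SY}. Two harmonic maps from a connected domain into $S^2$ with the same pull-back metric differ by an isometry, and by a rotation if their Jacobians agree as well. (They are analytic, and either have rank two on an open set or map into great circles.)

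Let $f$ be a conformal CMC immersion and put $E_1=e^{-\sigma}f_x$, $E_2=e^{-\sigma}f_y$. Its \emph{Gauss map} $\omega=f\wedge N$ satisfies $\Delta\omega+|\nabla\omega|^2\omega=0$. Suppose that the frame $(f,N,E_1,E_2)$ is positively oriented and that
\begin{equation}\label{kappa}
N_x=-\kappa_1f_x,\quad N_y=-\kappa_2f_y,\quad \kappa_{1,2}=H\pm qe^{-2\sigma}
\end{equation}
with constants $H,q$. From $\omega_x=f_x\wedge(N+\kappa_1f)$ and $\omega_y=f_y\wedge(N+\kappa_2f)$ one computes that $\nu_\pm$ have the invariants
\begin{equation}\label{inv}
A=(1+H^2)e^{2\sigma},\qquad B=q^2e^{-2\sigma},\qquad \phi_\pm=q(H\pm i),
\end{equation}
and \eqref{bochner} is the Gauss equation $\Delta\sigma=B-A$. The structure equations give
\begin{equation}\label{frame}
d(E_1+iE_2)=-i(\sigma_xdy-\sigma_ydx)(E_1+iE_2)+O(|\nabla\omega|).
\end{equation}
The surfaces with the same Gauss map as $f$ are the parallel surfaces $f^t=\cos t\,f+\sin t\,N$ with constant $t$. Their metric is $e^{2\sigma}(\lambda_1^2dx^2+\lambda_2^2dy^2)$, where $\lambda_j=\cos t-\kappa_j\sin t$, and
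\begin{equation}\label{parallel}
|f^t_x|^2-|f^t_y|^2=-4q\sin t\,(\cos t-H\sin t).
\end{equation}

\subsection{Harmonic maps on the rectangle}
Let $\ell\in\{1,2\}$. For $I\subset\{1,2,3,4\}$ with $\ell$ elements let $n_I$ and $b_I$ be the wedge products in increasing order, and put $\psi_I=\ip\psi{n_I}$ for $\psi\in\Lambda^\ell\R^4$. The subspace $\Lambda_i=\Lambda^\ell(n_i^\perp)$ is given by $\psi_I=0$ for all $I\ni i$. Let $p_i$ be the orthogonal projection onto it. We set
\[\cH^\ell=\{\psi\in H^1(R,\Lambda^\ell\R^4)\mid \psi\in\Lambda_i\text{ on }e_i\},\qquad Q_V(\psi)=\int_R|\nabla\psi|^2-V|\psi|^2.\]
Unless stated otherwise $\ell=2$ and $\cH=\cH^2$. At the four corners the boundary conditions then leave only the lines spanned by $b_{14}$ (at $0$), $b_{24}$, $b_{13}$ and $b_{23}$. We call these four the \emph{corner indices}.

We call $\omega\in\cH$ \emph{harmonic} if $|\omega|=1$ and $Q_V(\omega,\psi)=0$ for all bounded $\psi\in\cH$, where $V=|\nabla\omega|^2$. This includes the natural boundary condition $p_i\partial_n\omega=0$ on $e_i$. Hence $\omega$ extends across $e_i$ by the reflection in $n_i^\perp$, and also around the corners other than $0$, where the two reflections commute. The Gauss map of a CMC quadrilateral is harmonic in this sense, because a point has zero capacity.

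\begin{Lem}\label{reg}
Consider a set of harmonic maps in $\cH$, with $c$ in a compact set and $\tau$ bounded below, whose energy on discs of radius $s$ tends to zero uniformly as $s\to0$. These maps are continuous on $R$ and smooth on $R^*$, all their derivatives are uniformly bounded away from $0$, and $|\nabla\omega|\le Cr^{\delta-1}$ near $0$ with uniform $C,\delta>0$. In particular, harmonic maps which converge in $H^1$ converge in $W^{1,p}$ for some $p>2$, and smoothly on compact subsets of $R^*$.
\end{Lem}
\begin{proof}
Weakly harmonic maps from surfaces are smooth \cite{He}, and on a disc of radius $2s$ with small energy $E$ they satisfy $s^2V\le CE$, with corresponding bounds for higher derivatives, on the concentric disc of radius $s$ \cite{SU}. After reflection this proves everything away from $0$.

Let $D_s=R\cap\{r<s\}$ with $s$ small. On the arc $r=s$ the same estimate bounds $s^2V$, and so the square of the oscillation of $\omega$, by $C\int_{D_{2s}\setminus D_{s/2}}V$. The endpoints of the arc are mapped to $\Lambda_2$ and $\Lambda_3$. Therefore $|\omega-b|^2$ obeys the same bound, where $b=\pm\hat b_{14}$ and the sign is independent of $s$. In particular $\ip\omega b\ge\frac12$ near $0$. Let $\eta$ be a standard cutoff between $D_s$ and $D_{2s}$. Testing with $\eta^2(\omega-b)$ gives
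\[\int\eta^2V\ip\omega b\le2\int\eta|\nabla\eta||\nabla\omega||\omega-b|,\qquad\text{so}\qquad\int_{D_s}V\le C\int_{D_{4s}\setminus D_{s/2}}V.\]
Hence $\int_{D_{s/2}}V\le\frac C{C+1}\int_{D_{4s}}V$. Iteration gives $\int_{D_s}V\le Cs^{2\delta}$, and the pointwise bound follows.
\end{proof}

\section{Ground states}\label{s2}

\subsection{The positive cone}
For $\ell\in\{1,2\}$ let
\[K=\{\psi\in\Lambda^\ell\R^4\mid\psi_I\ge0\text{ for all }I\}\]
be the cone spanned by the $b_I$. It has two properties. First,
\begin{equation}\label{acute}
\ip{b_I}{b_J}\ge0\quad\text{for all }I,J.
\end{equation}
Indeed, by Jacobi's formula for the minors of an inverse matrix, these numbers are positive multiples of minors of the positive definite tridiagonal matrix $(|\ip{n_i}{n_j}|)$. Such minors are zero or products of principal minors and off-diagonal entries. Secondly, the projection of $n_j$ to $n_i^\perp$ is $n_j+c_{ij}n_i$, and $c_{ij}=0$ unless $|i-j|=1$. So for $i\notin I$
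\begin{equation}\label{proj}
(p_i\psi)_I=\psi_I+\sum_{j\in I}c_{ij}\,\psi_{I-j+i},
\end{equation}
where $I-j+i$ is obtained by replacing $j$ with $i$. In particular $p_iK\subset K$.

Let $\psi^+$ be the point of $K$ nearest to $\psi$, and $\psi^-=\psi-\psi^+$. If $\psi\in\Lambda_i$, then $p_i\psi^+\in K$ is at least as near to $\psi$, so $\psi^+\in\Lambda_i$. The map $\psi\mapsto\psi^+$ is Lipschitz, and on each of finitely many cones it is an orthogonal projection. Consequently
\begin{equation}\label{moreau}
\psi\in\cH^\ell\ \Longrightarrow\ \psi^\pm\in\cH^\ell,\quad\ip{\psi^+}{\psi^-}=0,\quad\ip{\nabla\psi^+}{\nabla\psi^-}=0\quad\text{a.e.}
\end{equation}

Join $I$ to $I-j+i$ whenever $j\in I$, $i\notin I$ and $c_{ij}>0$, and call the connected components \emph{blocks}. The space $\R^4$ splits orthogonally according to the components of the graph with edges $\{c_{ij}>0\}$, and the blocks $\cB$ label the induced orthogonal summands of $\Lambda^\ell\R^4$. So $K$, $\cH^\ell$ and $Q_V$ split accordingly, and we write $\psi=\sum\psi_\cB$. For $\ell=2$ and $c\in\cC_+$ every block contains a corner index, because $12$ is joined to $13$ and $34$ to $24$.

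We call $\psi$ \emph{strictly positive} on $\cB$ if, for each $I\in\cB$, $\psi_I>0$ in the interior of $R$ and on the open edges $e_i$ with $i\notin I$.

\begin{Lem}\label{PF}
Let $V\in L^s(R)$, $s>1$, be smooth on $R^*$. On each block the lowest eigenvalue of $Q_V$ is simple and has a strictly positive eigenfunction. Every eigenfunction with values in $K$ belongs to this eigenvalue.
\end{Lem}
\begin{proof}
We work on one block. Let $\psi\neq0$ be an eigenfunction with values in $K$. Each $\psi_I\ge0$ solves a scalar equation $\Delta\psi_I+(V+\lambda)\psi_I=0$. So it vanishes identically, or else it is positive inside and its outward derivative is negative at each of its zeros on an open edge. For $i\notin I$ the natural boundary condition and \eqref{proj} give
\[\partial_n\psi_I=-\sum_{j\in I}c_{ij}\,\partial_n\psi_{I-j+i}\ge0\quad\text{on }e_i,\]
since the $\psi_{I-j+i}$ vanish on $e_i$. Thus if $\psi_I\equiv0$, all components joined to $I$ vanish identically, and if $\psi_I\not\equiv0$, it has no zero on the open edge $e_i$. Hence $\psi$ is strictly positive.

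Now let $\psi\ne0$ be an eigenfunction for the lowest eigenvalue. By \eqref{moreau}, $\psi^+$ lies in the same eigenspace. If $\psi^+\neq0$, it takes values in the interior of the cone, which forces $\psi=\psi^+$. Since $\psi^+$ and $(-\psi)^+$ cannot both vanish, $\psi$ or $-\psi$ is strictly positive. By \eqref{acute} two strictly positive maps are never $L^2$-orthogonal, and the lemma follows.
\end{proof}

\subsection{Minimizing maps}
\begin{Def}
A \emph{ground state} is a map $\omega\in\cH$ with $|\omega|=1$ and values in $K$ such that $Q_V\ge0$ on $\cH$ for $V=|\nabla\omega|^2$.
\end{Def}

Since $Q_V(\omega)=0$, a ground state lies in $\ker Q_V$ and is harmonic. It minimizes energy, because for every $\omega'\in\cH$ of unit length
\begin{equation}\label{min}
\int|\nabla\omega'|^2-\int|\nabla\omega|^2=Q_V(\omega')\ge0.
\end{equation}
A small disc meets at most two edges, so $Q_V$ can be tested with $\eta b_I$ for a suitable $I$ and a logarithmic cutoff $\eta$. This bounds the energy on discs of radius $s$ by $C/|\log s|$. Thus Lemma \ref{reg} applies uniformly to all ground states with $c$ in a compact set and $\tau$ bounded below.

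\begin{Lem}\label{gs}
Let $c\in\cC_+\cup\{0\}$.
\begin{enumerate}
\item If $c\in\cC_+$, every harmonic $\omega$ with values in $K$ is a ground state. It is strictly positive on all blocks, $\ker Q_V$ is spanned by the $\omega_\cB$, and
\begin{equation}\label{nondeg}
\psi\in\ker Q_V,\quad\ip\psi\omega\equiv0\quad\Longrightarrow\quad\psi=0.
\end{equation}
\item There is at most one ground state.
\item For a ground state, $Q_V$ is positive definite on the scalar functions in $H^1_0(R)$.
\item Ground states for data $(c_n,\tau_n)\to(c,\tau)$ converge in $H^1$ to a ground state.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) At each corner $\omega$ is the unit vector $\hat b_I$ of the corresponding corner index. So no $\omega_\cB$ vanishes, and by Lemma \ref{PF} each $\omega_\cB$ spans the lowest eigenspace of its block. If $\psi=\sum a_\cB\omega_\cB$ is pointwise orthogonal to $\omega$, evaluation at the corners gives $a_\cB=0$.

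(2) Let $\omega,\omega'$ be ground states. Both minimize energy, so $\omega'\in\ker Q_V$ by \eqref{min}. On each block both are therefore nonnegative multiples of the lowest eigenfunction. The corner values show that they agree on every block containing a corner index. This leaves the blocks $12$ and $34$ for $c=0$, where $\omega_{12}^2+\omega_{34}^2=\omega_{12}'^2+\omega_{34}'^2$. Restricting to $e_1$ gives $\omega_{34}=\omega'_{34}$, and then $\omega_{12}=\omega'_{12}$.

(3) If $\chi\in H^1_0$ is nonzero and $Q_V(\chi)\le0$, then $\chi b_{14}$ is a lowest eigenfunction which vanishes on $e_2$. This contradicts Lemma \ref{PF}.

(4) The energies are bounded. A weak limit $\omega$ has unit length and values in $K$, and the inequality $\int|\nabla\omega_n|^2|\psi|^2\le\int|\nabla\psi|^2$ passes to the limit by lower semicontinuity. Taking for $\psi$ the map with the components of $\omega$ shows $\limsup\int|\nabla\omega_n|^2\le\int|\nabla\omega|^2$. So the convergence is strong, and by (2) the whole sequence converges.
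\end{proof}

\subsection{The ground states of CMC tori}
Let $c=0$, so that $b_i=n_i$ is orthonormal and each block is a single index. By \eqref{swap} we may assume $\tau\le1$. We put $m=\frac\pi{2\tau}$.

\begin{Lem}\label{tori}
For $c=0$ and $\tau\le1$ the ground state exists, takes values in $\Gr$, and has the form
\begin{equation}\label{rot}
\omega=(z_1n_1+z_2n_2)\wedge(\sin my\;n_3+\cos my\;n_4)+z_3\,n_1\wedge n_2,\qquad z=z(x).
\end{equation}
If $\tau\ge1/\sqrt3$, then $z=(\cos\frac{\pi x}2,\sin\frac{\pi x}2,0)$. If $\tau<1/\sqrt3$, then $z_3>0$ on $(0,1)$. The elements of $\ker Q_V$ tangent to $\Gr$ along $\omega$ are the multiples of $\sin(\pi x)b_{12}$ if $\tau=1/\sqrt3$, and only $0$ otherwise. For $\tau=1$, \eqref{nondeg} holds.
\end{Lem}
\begin{proof}
Minimize $\int_0^1|z'|^2+m^2(1-z_3^2)$ among curves in $S^2$ from $(1,0,0)$ to $(0,1,0)$. Taking absolute values we may assume $z_j\ge0$. Then \eqref{rot} is a harmonic map with values in $K\cap\Gr$ and $V=|z'|^2+m^2(1-z_3^2)$. By Lemma \ref{PF}, $Q_V\ge0$ on the four corner blocks, and on the block $12$ if $z_3\not\equiv0$. If $z_3\equiv0$, it is nonnegative on the block $12$ by the second variation of the minimizer. The quantity $\varkappa=|z'|^2-m^2(1-z_3^2)$ is constant, and comparison with the great circle arc gives $\varkappa\le\int_0^1V\le\frac{\pi^2}4+m^2\le2m^2$. Hence
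\[V=\varkappa+2m^2(1-z_3^2)\le4m^2=\pi^2/\tau^2,\]
and $Q_V\ge0$ on the block $34$. So $\omega$ is the ground state.

For the great circle arc $V=\frac{\pi^2}4+m^2$. The lowest eigenvalues on the blocks $12$ and $34$ are then $\pi^2-V$ and $\pi^2/\tau^2-V>0$, and the first has the sign of $\tau-1/\sqrt3$. By uniqueness this determines when $z_3$ vanishes. An element $\psi\in\ker Q_V$ orthogonal to $\omega$ has no corner components, by evaluation at the corners. This proves the remaining claims for $\tau\ge1/\sqrt3$. For $\tau<1/\sqrt3$ the equations $0=\ip\psi\omega=z_3\psi_{12}$ and $0=\ip\psi{*\omega}=z_3\psi_{34}$ give $\psi=0$.
\end{proof}

\section{From ground states to surfaces}\label{s3}

\subsection{A hidden symmetry}
We call a map in $\cH$ with values in $\Gr$ \emph{critical} if it is a critical point of the energy among such maps. In general the two factors $\nu_\pm$ of a critical map may have different energy densities. The next lemma rules this out near a ground state.

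\begin{Lem}\label{sym}
Let $\omega\in W^{1,p}$, $p>2$, be critical. Then $\phi_+=\overline{\phi_-}$ is a constant $\phi$. If $\phi\ne0$ and $Q_V$, $V=|\nabla\omega|^2$, is positive definite on $H^1_0(R)$, then $\omega$ is harmonic, and $A_+=A_-=A$ is positive on $R^*$ and even across the edges. Near $0$ we then have $\frac12\log A+\gamma\log r\in W^{2,p/2}$ for some $\gamma\in(-1,1)$.
\end{Lem}
\begin{proof}
By reflection $\nu_\pm$ extend to smooth harmonic maps. Each reflection exchanges them and reverses the orientations of domain and target. So $\phi_+$ and $A_+$ are even functions on the torus $\C/(2\Z+2i\tau\Z)$ punctured at $0$, with $\phi_-(w)=\overline{\phi_+(\bar w)}$ and $A_-(w)=A_+(\bar w)$. The holomorphic function $\phi_+$ is integrable, so it has at most a simple pole. Being even, it is constant.

If $\phi\ne0$, write $A_+=|\phi|e^{2u}$. By \eqref{bochner},
\[\Delta u+2|\phi|\sinh2u=0,\qquad 4|\phi|\cosh2u=|\nabla\nu_+|^2\in L^{p/2}.\]
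Thus $u\in L^2$ and $\Delta u\in L^{p/2}$ off the puncture. It follows that $u+\gamma\log r\in W^{2,p/2}$ near $0$ for some $\gamma$, and $|\gamma|<1$ because $\cosh2u$ is integrable. With $\tilde u(w)=u(\bar w)$, the function $\chi=u-\tilde u$ therefore lies in $H^1_0(R)$. The convexity of $\cosh$ gives
\begin{align*}
\int|\nabla\chi|^2&=2|\phi|\int(\sinh2u-\sinh2\tilde u)\chi\\
&\le2|\phi|\int(\cosh2u+\cosh2\tilde u)\chi^2=\int V\chi^2.
\end{align*}
Hence $\chi=0$. So $|\nabla\nu_+|^2=|\nabla\nu_-|^2=V$, and $\Delta\omega+V\omega=0$.
\end{proof}

\subsection{The embedded quadrilateral}
\begin{Pro}\label{surf}
Let $c\in\cC_+\cup\{0\}$, and let $\omega$ be a ground state with values in $\Gr$. There is exactly one CMC quadrilateral $f$ with Gauss map $\omega$, positively oriented frame, and $E_1=n_2$ on $e_2$. It satisfies \eqref{kappa} with $q\ne0$, and its inner conormal along $e_i$ is $n_i$. If $c\in\cC_+$, then $f$ embeds $R$ into $T$ with $f^{-1}(F_i)=e_i$.
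\end{Pro}
\begin{proof}
Since $\omega$ is harmonic, $|\nabla\nu_\pm|^2=V$. If $\phi$ were real, $\nu_+$ and $\nu_-$ would have the same pull-back metric. They would differ by an isometry, and $\omega$ would lie in a three-dimensional subspace. But its four corner values are linearly independent. So $\phi=q(H+i)$ with $q\neq0$, and Lemma \ref{sym} applies by Lemma \ref{gs}(3).

Define $\sigma$ by $(1+H^2)e^{2\sigma}=A$. Then \eqref{bochner} is the Gauss equation for \eqref{kappa}, and the Codazzi equation holds because $H$ and $q$ are constant. Bonnet's theorem gives a CMC immersion $f$ of $R^*$ with positive frame. By \eqref{inv} the factors of its Gauss map have the same invariants as $\nu_\pm$. As $SO(4)$ covers $SO(3)\times SO(3)$, we can rotate $f$ so that $f\wedge N=\omega$. Along $e_i$ we have $\omega\in\Lambda_i$, so $f,N\perp n_i$ and the inner conormal is $\varepsilon_in_i$ with $\varepsilon_i=\pm1$. Replacing $(f,N)$ by $(-f,-N)$ if necessary, we get $\varepsilon_2=1$. By Lemma \ref{reg}, $f$ and $N$ extend continuously to $0$. Uniqueness follows from \eqref{parallel}, since the conformal parallel surfaces other than $\pm f$ have $\lambda_1\lambda_2<0$ and hence a negative frame.

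Put $J_{ij}=\ip{E_1\wedge E_2}{n_i\wedge n_j}$. Since $E_1\wedge E_2=*\omega$, we have
\[J_{ij}=\det(n_i,n_j,n_k,n_l)\,\ip\omega{b_k\wedge b_l},\qquad\{i,j,k,l\}=\{1,2,3,4\},\quad k<l.\]
By \eqref{acute},
\begin{equation}\label{signs}
J_{12},\ J_{14},\ J_{23},\ J_{34}\ge0,\qquad J_{13},\ J_{24}\le0.
\end{equation}
For $c\in\cC_+$, strict positivity of $\omega$ shows that $J_{ij}\neq0$ in the interior and on the open edges $e_i$ and $e_j$.

Next we integrate \eqref{frame} along a small arc around $0$ from $e_3$ to $e_2$. The flux of $\nabla\sigma$ through the arc tends to $-\gamma\pi/2$. So $E_1+iE_2$ is multiplied by $e^{i\gamma\pi/2}$, up to an error tending to zero. As $E_2=\varepsilon_3n_3$ on $e_3$ and $E_1=n_2$ on $e_2$, we obtain
\[\sin\tfrac{\gamma\pi}2=\varepsilon_3\cos\theta,\qquad \varepsilon_3J_{23}|_{e_2}=\varepsilon_3\ip{E_2}{n_3}|_{e_2}\to\cos\tfrac{\gamma\pi}2>0.\]
Hence $\varepsilon_3=1$ and $\gamma=1-2\theta/\pi$, and $f$ is a CMC quadrilateral.

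Along $e_i$ the tangential derivative of $f_j$ is $\pm e^\sigma J_{ij}$. Thus \eqref{signs} gives the first two rows of the following table of signs. Evaluating these rows at the far endpoints of $e_2$ and $e_3$ shows $\varepsilon_4=\varepsilon_1=1$, and this gives the other two rows.
\[\begin{array}{c|cccc}
&f_1&f_2&f_3&f_4\\\hline
\partial_y\text{ on }e_2&-&0&+&-\\
\partial_x\text{ on }e_3&-&+&0&-\\
\partial_y\text{ on }e_1&0&-&+&-\\
\partial_x\text{ on }e_4&-&+&-&0
\end{array}\]
For $c\in\cC_+$ the signs are strict on the open edges. Then $(f_2,f_3)$ maps $\partial R$ injectively onto a Jordan curve in the closed positive quadrant, which meets the axes only along $e_2$ and $e_3$. In the interior its Jacobian $e^{2\sigma}J_{23}$ is positive. By degree theory it is injective on $R$, with $f_2>0$ off $e_2$ and $f_3>0$ off $e_3$. The table also shows that $f_1>0$ on $\partial R\setminus e_1$ and $f_4>0$ on $\partial R\setminus e_4$. Since $J_{14}\ne0$, neither function has an interior critical point, so both are positive inside.
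\end{proof}

\begin{Exa}\label{exa}
Let $c=0$ and $\tau\le1$. The map \eqref{rot} is equivariant under rotations of the $(n_3,n_4)$-plane, so $f$ is a surface of revolution with profile curve $f|_{e_3}$. Along this curve $f_1$ decreases strictly to $0$ and $f_2$ increases strictly from $0$, while the radius $f_4$ has derivative $-e^\sigma z_3$. So $f$ is a sixteenth of a homogeneous torus if $\tau\ge1/\sqrt3$. Otherwise it is a sixteenth of an embedded $2$-lobed Delaunay torus, and the corner $0$ lies on a bulge.
\end{Exa}

\section{The flow for all times}\label{s4}

\subsection{Flowing from homogeneous tori and from bulges}
\begin{Lem}\label{ift}
Let $\omega$ be a ground state with values in $\Gr$ for the data $(c,\tau)$, and suppose that no nonzero element of $\ker Q_V$ is tangent to $\Gr$ along $\omega$. For every $p>2$ close enough to $2$ and all nearby data there is a unique critical map near $\omega$ in $W^{1,p}$. It depends real analytically on the data.
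\end{Lem}
\begin{proof}
We work on the unit square and describe maps by their components $\psi_I$. Then the space $X_p$ of $W^{1,p}$ maps satisfying the boundary conditions of $\cH$ does not depend on the data. Let $Y_p=W^{1,p}\times W^{1,p}_0$. For $p>2$ the constraint $\Theta(\omega)=(|\omega|^2-1,\ip\omega{*\omega})$ maps $X_p$ to $Y_p$, because $\ip\omega{*\omega}=0$ on each $\Lambda_i$. At a zero of $\Theta$ the derivative $D\Theta$ has the right inverse $(h,h')\mapsto\frac12(h\omega+h'\,{*\omega})$. So the critical maps are the solutions $(\omega,\mu)\in X_p\times Y_{p'}^*$ of
\[\Theta(\omega)=0,\qquad2\int\ip{\nabla\omega}{\nabla\psi}=\mu(D\Theta(\omega)\psi)\quad\text{for all }\psi\in X_{p'},\]
and $\mu$ depends continuously on $\omega$ and the data. The system is analytic in the unknowns and in the data.

At the ground state $\mu=(V,0)$, and the linearization is
\[X_p\times Y_{p'}^*\to Y_p\times X_{p'}^*,\qquad(\psi,\dot\mu)\mapsto\big(D\Theta\,\psi,\ 2Q_V(\psi,\cdot)-\dot\mu\circ D\Theta\big).\]
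By Lemma \ref{reg} and the Sobolev inequality it is bounded for all $p$ in a neighbourhood of $2$. For $p=2$ it is invertible. Indeed, $D\Theta$ is onto, and on its kernel $Q_V$ is a positive definite compact perturbation of the Dirichlet integral, hence coercive. By odd and even reflection the spaces involved are retracts of Sobolev spaces on a torus, so they form complex interpolation scales. Sneiberg's theorem \cite{Sn} says that an operator between such scales which is invertible at an interior parameter is invertible at all nearby parameters. The analytic implicit function theorem finishes the proof.
\end{proof}

\begin{The}\label{main}
For all $c\in\cC_+\cup\{0\}$ and $\tau>0$ the ground state exists and takes values in $\Gr$. The corresponding CMC quadrilaterals $f_{c,\tau}$ form a continuous family with the following properties.
\begin{enumerate}
\item For $c\in\cC_+$, $f_{c,\tau}$ is embedded in $T$.
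\item $f_{0,\tau}$ is a piece of a homogeneous torus if $1/\sqrt3\le\tau\le\sqrt3$. Otherwise it is a piece of a $2$-lobed Delaunay torus, with the corner $0$ on a bulge.
\item Near every point other than $(0,3^{\pm1/2})$, the family $(f,N,H)$ is real analytic in $(c,\tau)$, with $f,N\in W^{1,p}$ for some $p>2$, and it is the only continuous family of CMC quadrilaterals through that member.
\end{enumerate}
In particular, for every $\tau$ the flow starting at $f_{0,\tau}$ has an embedded solution for all $\rho\in[0,\frac12)$. This solution is unique if $\tau\ne3^{\pm1/2}$.
\end{The}
\begin{proof}
For $c=0$ existence is Lemma \ref{tori}. Let $\mathcal S\subset\cC_+\times(0,\infty)$ be the set of data admitting a ground state with values in $\Gr$. It is closed by Lemma \ref{gs}(4). Let $\omega$ be the ground state at a point of $\mathcal S$, or at the point $(0,1)$ of the Clifford torus. We claim that $\mathcal S$ contains all nearby points of $\cC_+\times(0,\infty)$. Since this set is connected, existence follows.

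In both cases \eqref{nondeg} holds, so Lemma \ref{ift} applies. Let $\omega_n\to\omega$ be the resulting critical maps for a convergent sequence of data with $c_n\in\cC_+$. The conditions $\phi\ne0$ and $Q_V>0$ on $H^1_0$ hold for $\omega$ and are open in $W^{1,p}$. By Lemma \ref{sym}, $\omega_n$ is harmonic for large $n$.

Suppose that $\omega_n^-\neq0$ along a subsequence, and put $\psi_n=\omega_n^-/\|\omega_n^-\|_{H^1}$. The equation for $\omega_n$ and \eqref{moreau} give
\[Q_{V_n}(\psi_n)=0.\]
Let $\psi$ be a weak limit of the $\psi_n$. Since $V_n\to V$ in $L^{p/2}$, we have $\int|\nabla\psi_n|^2=\int V_n|\psi_n|^2\to\int V|\psi|^2$. Thus $\psi\ne0$ and $Q_V(\psi)\le0$, so $\psi\in\ker Q_V$. On the other hand $\ip{\psi_n}{\omega_n}=|\psi_n||\omega_n^-|$, and $\omega_n^-\to0$ uniformly. So $\ip\psi\omega\equiv0$, contradicting \eqref{nondeg}. Hence $\omega_n$ takes values in $K$ for large $n$, and it is a ground state by Lemma \ref{gs}(1). This proves the claim.

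Statements (1) and (2) are Proposition \ref{surf} and Example \ref{exa}. By Lemmas \ref{gs}(4) and \ref{reg} the ground states vary continuously in $W^{1,p}$ and smoothly on compact subsets of $R^*$. So do $f$ and $N$, by the uniqueness in Proposition \ref{surf}. Away from $(0,3^{\pm1/2})$ the hypothesis of Lemma \ref{ift} holds by \eqref{nondeg} and Lemma \ref{tori}. Hence $\omega$, and with it $\phi$, $H$ and $q$, is analytic there.

To recover $f$, project the pair $(f,N)$ of a fixed member onto the nearby planes $\omega$ and orthonormalize. This gives an analytic family $(\tilde f,\tilde N)$ in $W^{1,p}$, and $f=\cos t\,\tilde f+\sin t\,\tilde N$ for a function $t$ with $dt=-\ip{d\tilde f}{\tilde N}$. The constant of integration is determined by $\int(|f_x|^2-|f_y|^2)=0$, and this zero is simple by \eqref{parallel}. So $f$ and $N$ are analytic. Finally, the Gauss maps of any continuous family of CMC quadrilaterals vary continuously in $W^{1,p}$ by Lemma \ref{reg}. If the family passes through $f_{c,\tau}$, they are locally the ground states by Lemma \ref{ift}, and \eqref{parallel} shows that the surfaces agree.
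\end{proof}

\subsection{Flowing from the necks of Delaunay tori}
Let $\tau<\tau_*=1/\sqrt3$. Applying $x\mapsto1-x$ and exchanging $n_1$ with $n_2$ turns $f_{0,\tau}$ into a piece of the same Delaunay torus with the corner $0$ on a neck. By the uniqueness of ground states, its Gauss map is \eqref{rot} with $z_3$ replaced by $-z_3$. This is the second possible starting point of the flow. By \eqref{swap} the next theorem applies equally to $\tau$ slightly larger than $\sqrt3$.

\begin{The}\label{neck}
There are $C,\varepsilon>0$ such that, for $\tau_*-\varepsilon<\tau<\tau_*$, no solution of the flow from the neck exists beyond the time $\rho=C(\tau_*-\tau)$.
\end{The}
\begin{proof}
Write $c=(0,t,0)$ with $t=\sin\pi\rho$, and let $\omega_*$ be the ground state for $(0,\tau_*)$. In the proof of Lemma \ref{ift} add the constraint $2\int\omega_{12}\sin\pi x=s$, the integral being over the unit square. By Lemma \ref{tori} this removes the kernel. We obtain an analytic family $\omega(s,\tau,t)$ of constrained critical points with energy $\mathsf e(s,\tau,t)$. The critical maps near $\omega_*$ correspond to the zeros of $\Phi=\partial_s\mathsf e$, and $\partial_s\omega=\sin(\pi x)b_{12}$ at $(0,\tau_*,0)$.

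The homogeneous tori give $\Phi(0,\tau,0)=0$. The minimum of $\mathsf e(\cdot,\tau_*,0)$ at $s=0$ is strict. Indeed, by \eqref{min} a nearby minimizer is of the form $\omega_*+s\sin(\pi x)b_{12}$, which has unit length only for $s=0$. By analyticity, $\Phi(s,\tau_*,0)<0$ on some interval $-s_0\le s<0$.

At $t=0$ the derivative of the inner product is $\partial_t|\psi|^2=2(\psi_{12}\psi_{13}+\psi_{24}\psi_{34})$, and the other constraints can be written independently of $t$. Differentiating the Lagrangian in $t$ and then in $s$, we find at $(0,\tau_*,0)$
\begin{align*}
\partial_t\Phi&=2\int_R\big(\nabla\sin\pi x\cdot\nabla\omega_{13}-V\omega_{13}\sin\pi x\big)\\
&=-2m\int_0^1\sin\pi x\,\cos\tfrac{\pi x}2\,dx<0.
\end{align*}
After decreasing $s_0$, there is thus $a>0$ such that, for $-s_0\le s\le0$, small $t\ge0$ and $\tau$ near $\tau_*$,
\[\Phi(s,\tau,t)\le\Phi(s,\tau_*,0)+C|\tau-\tau_*|-at,\qquad\Phi(0,\tau,t)\le-at.\]
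For $\tau$ close to $\tau_*$ the flow from the neck starts at some $s\in(-s_0,0)$. It follows the zeros of $\Phi$ continuously, and while $t$ is small it can reach neither $s=0$ nor $s=-s_0$. Hence $at\le C|\tau-\tau_*|$ along it.
\end{proof}

\subsection{Degenerating the conformal type}
Let $W(c,\tau)=(1+H^2)\Area(f_{c,\tau})=\int A$ be the Willmore energy of $f_{c,\tau}$, and $\cE(c,\tau)=2\int(A+B)$ the energy of the ground state. Integrating $\Delta\sigma=B-A$ gives $\int(A-B)=\theta-\frac\pi2$, so
\begin{equation}\label{EW}
\cE=4W+\pi-2\theta.
\end{equation}
Let $S=[0,1]\times[0,\infty)$. Let $Z$ be the intersection of $T$ with the sphere centred at $\hat b_4$ which passes through $\hat b_3$. The edge from $\hat b_4$ to $\hat b_3$ is orthogonal to $F_4$, so $Z$ is a triangle with sides in $F_1,F_2,F_3$.

\begin{Lem}\label{deg}
If $c_n\to c\in\cC_+$ and $\tau_n\to\infty$, then $W(c_n,\tau_n)\to\alpha+\theta-\frac\pi2>0$. The maps $f_{c_n,\tau_n}$ converge smoothly on compact subsets of $S\setminus\{0\}$ to a conformal parametrization of $Z$. Their images converge to $Z$ in the Hausdorff sense, and their areas to the area of $Z$.
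\end{Lem}
\begin{proof}
We suppress the index $n$. The triangle $\{v\in S^3\cap b_4^\perp\mid v_1,v_2,v_3\ge0\}$ has area $\alpha+\theta-\frac\pi2$. If $\xi$ maps $S$ conformally onto it, respecting the labels of the sides, then $\xi\wedge\hat b_4$ satisfies the boundary conditions on $e_1,e_2,e_3$. Its energy is twice that area, and it tends exponentially to $\pm\hat b_{34}$. The same construction with $3$ and $4$ exchanged gives a map of energy $2\alpha$ for the other end. Choosing the signs to match and gluing, we get from \eqref{min}
\begin{equation}\label{upper}
\tfrac12\cE\le2\alpha+\theta-\tfrac\pi2+o(1).
\end{equation}

Given any $L_n\to\infty$ with $L_n<\tau_n$, choose $Y\in[L_n/2,L_n]$ with $\int_0^1V(x,Y)dx\to0$. Put $\vartheta=-\int_0^1\sigma_y(x,Y)dx$. Along this segment $E_1$ turns from $n_2$ to $-n_1$, so \eqref{frame} gives $\cos\vartheta\to\cos\alpha$. In particular $|\vartheta|\ge\alpha-o(1)$. By the Gauss equation
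\[\int_{y>Y}(B-A)=\vartheta,\qquad\int_{y<Y}(A-B)=\vartheta+\theta-\tfrac\pi2.\]
Hence $\frac12\cE\ge|2\vartheta+\theta-\frac\pi2|$. As $\theta<\frac\pi2$, \eqref{upper} excludes $\vartheta\le-\alpha+o(1)$. So $\vartheta\ge\alpha-o(1)$, and the identity
\[\tfrac12\cE=2\vartheta+\theta-\tfrac\pi2+2\int_{y<Y}B+2\int_{y>Y}A\]
shows that equality holds asymptotically in \eqref{upper} and that both integrals tend to zero. With \eqref{EW} this gives the limit of $W$. Since $L_n$ was arbitrary, $\limsup_n\int_{y>L}A\to0$ as $L\to\infty$.

Next we show that $A$ decays exponentially in $y$, uniformly in $n$. Let $U=\frac12\log A$ and $\bar U(y)=\int_0^1U\,dx$. Then
\[\bar U'(y)=\int_{\{y'>y\}}(A-B)=\int_{\{y'>y\}}(2A-\tfrac12V).\]
Since $\Lambda_1\cap\Lambda_2\cap\Lambda_4=0$, the Poincar\'e inequality bounds $\int_{y>\tau-1}V$ from below. So there are $L$ and $a>0$ such that $\bar U'\le-a$ on $[L,\tau-1]$ for large $n$, and $\bar U'$ is bounded on $[\tau-1,\tau]$. On the torus of Lemma \ref{sym} we have $\Delta U=B-A-2\pi\gamma\delta_0$. Thus $U-\bar U$ is the convolution of the right hand side with the periodization in $y$ of $\frac1{2\pi}\log|1-e^{-\pi|y|+i\pi x}|$. This kernel decays exponentially, and $V$ is bounded in $L^1$ and bounded away from $0$. Hence $|U-\bar U|\le C$ for $y\ge1$, and so $\sqrt A\le Ce^{-ay}$ there. Near $0$ we have $\sqrt A\le Cr^{\delta-1}$.

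It follows that $f(R)$ has diameter at most $C(1+H^2)^{-1/2}$. It meets all four faces of $T$, so $H$ is bounded. A subsequence now converges locally smoothly on $S\setminus\{0\}$. The limit of $A$ has positive integral, so it is positive by Harnack's inequality, while $B\to0$. Therefore the limit is a totally umbilic conformal immersion into $T$. It is orthogonal to $n_i^\perp$ for $i=1,2,3$, so it lies in a sphere centred at $\hat b_4$. By the exponential decay it tends to a point of $F_1\cap F_2\cap F_4=\{\hat b_3\}$ as $y\to\infty$. So it maps $S$ into $Z$, taking sides to sides, and it is the conformal parametrization of $Z$. The exponential decay also gives the convergence of images and areas.
\end{proof}

\subsection{The Willmore energy along the family}
\begin{Lem}\label{first}
Let $f$ be a minimal CMC quadrilateral with image in $T$. Then $\frac12\int|\nabla h|^2\ge\Area(f)$ for every $h\in\cH^1$ with $|h|=1$. In particular $\Area(f)\le\frac{\pi^2}{8\tau}$.
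\end{Lem}
\begin{proof}
With $V=|\nabla f|^2$, the map $f\in\cH^1$ lies in $\ker Q_V$, takes values in $K$, and has no vanishing component. Lemma \ref{PF} for $\ell=1$ gives $Q_V(h)\ge0$. For the last claim let $h=h(y)$ run along the edge from $\hat b_4$ to $\hat b_3$, whose length is at most $\frac\pi2$.
\end{proof}

\begin{The}\label{mono}
For each $c\in\cC_+$ there is exactly one $\tau_0$ for which $f_{c,\tau_0}$ is minimal. The function $W(c,\cdot)$ is strictly decreasing on $(0,\tau_0]$ and strictly increasing on $[\tau_0,\infty)$. If $\alpha=\beta$, then $\tau_0=1$.
\end{The}
\begin{proof}
Since the ground state minimizes energy, $\partial_\tau\cE=\frac1\tau\int(|\omega_x|^2-|\omega_y|^2)=4Hq$. So the critical points of the analytic function $W=W(c,\cdot)$ are the zeros of $H$. By Lemma \ref{first}, $W$ is not constant. We show that every critical point $\tau_0$ is a local minimum. Then there is at most one, and the monotonicity follows once there is one.

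For $\tau$ near $\tau_0$ the function $\sigma+\gamma\log r$ is uniformly bounded, since its Laplacian is bounded in $L^{p/2}$ near $0$. As $\gamma>0$, the principal curvatures are uniformly bounded. For small $|t|$ the factors $\lambda_1,\lambda_2$ of the parallel surface $f^t_{c,\tau}$ are therefore close to $1$. By the measurable Riemann mapping theorem this surface is conformally a rectangle, of some modulus $M(\tau,t)$ which is continuous in $t$. Using $x$ and $y/\tau$ as test functions for the two extremal lengths gives
\[\tau^2\Big(\int_R\frac{\lambda_1}{\lambda_2}\Big)^{-1}\le M(\tau,t)\le\int_R\frac{\lambda_2}{\lambda_1}.\]
Now $\lambda_2-\lambda_1=2qe^{-2\sigma}\sin t$. Fix a small $t_1$ with $qt_1>0$. The bounds give $M(\tau,-t_1)<\tau_0<M(\tau,t_1)$ for $\tau=\tau_0$, and by dominated convergence for all nearby $\tau$. So some $f^t_{c,\tau}$ has modulus $\tau_0$, and its conformal parametrization is admissible in Lemma \ref{first} for $f_{c,\tau_0}$. Since $\lambda_1\lambda_2\le(\cos t-H\sin t)^2\le1+H^2$, we conclude
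\[W(\tau_0)=\Area(f_{c,\tau_0})\le\Area(f^t_{c,\tau})\le W(\tau).\]

It remains to find a critical point. If $\alpha=\beta$, then $W(\tau)=W(1/\tau)$ by \eqref{swap}, so $\tau_0=1$ is one. The set of $c\in\cC_+$ for which one exists is open, because it is a strict local minimum. This set is also closed. Indeed, for $c_n\to c$ the critical points cannot tend to $\infty$ by Lemmas \ref{deg} and \ref{first}, nor to $0$ by \eqref{swap}. As $\cC_+$ is connected, the proof is complete.
\end{proof}

\section{Closed surfaces}\label{s5}

\subsection{Reflection surfaces}
Let $(\alpha,\theta,\beta)=(\frac\pi{k_1},\frac\pi{k_2},\frac\pi{k_3})$ with integers $k_1,k_3\ge2$ and $k_2\ge3$. Then $T$ is a fundamental domain of the finite group $\Gamma=[k_1,k_2,k_3]$ generated by the reflections in its faces. We put
\[\Sigma_\tau=\Gamma\cdot f_{c,\tau}(R).\]

\begin{Lem}\label{closed}
The $\Sigma_\tau$, $\tau>0$, form a real analytic family of smooth closed connected embedded CMC surfaces of genus $1+|\Gamma|\frac{k_2-2}{8k_2}$.
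\end{Lem}
\begin{proof}
Glue $|\Gamma|$ copies of $R$ according to the reflections to get a closed Riemann surface. Its Euler characteristic is $|\Gamma|(\frac1{2k_2}-\frac14)$. The equivariant extension of $f$ is injective because $f$ embeds $R$ into $T$ with $f^{-1}(F_i)=e_i$. It is a smooth immersion away from the copies of $0$. In the coordinate $w^{2/k_2}$ around such a point it solves the CMC equation with $|df|$ bounded above and below. So it is a smooth immersion there too.

Identify the rectangles for $\tau$ near $\tau_1$ by $y\mapsto y+(\tau-\tau_1)\eta(y)$, where $\eta=0$ near $0$ and $\eta=1$ near $\tau_1$. This gives an analytic family of smooth conformal structures on one closed surface. By \eqref{nondeg} the Gauss map is a non-degenerate equivariant harmonic map into $\Gr$. The implicit function theorem in H\"older spaces continues it analytically, and by Lemma \ref{ift} the continuation consists of the ground states. The surfaces are recovered as in the proof of Theorem \ref{main}.
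\end{proof}

We say that a smooth closed embedded $\Gamma$-invariant surface $\Sigma$ is \emph{quadrilateral} if it meets the faces of $T$ orthogonally and $\Sigma\cap T$ is a disc bounded by four arcs, lying in $F_2,F_3,F_1,F_4$ in this order. Then $\Sigma\cap T$ has a conformal parametrization $h\colon R\to T$ with $h(e_i)\subset F_i$ for a unique $\tau$, the \emph{modulus} of $\Sigma$. We write $W(\Sigma)=\int_\Sigma(1+H^2)$.

\begin{The}\label{minimizing}
If $\Sigma$ is quadrilateral of modulus $\tau$, then $W(\Sigma)\ge W(\Sigma_\tau)$, with equality only if $\Sigma$ is congruent to $\Sigma_\tau$. If $\Sigma$ is minimal, it is congruent to $\Sigma_{\tau_0}$.
\end{The}
\begin{proof}
The Gauss map $\omega'$ of $h$ lies in $\cH$. Its energy density with respect to the induced metric is $4(1+H^2)$ minus twice the Gauss curvature. By Gauss--Bonnet, $\int|\nabla\omega'|^2=4W(h)+\pi-2\theta$. The inequality follows from \eqref{min} and \eqref{EW}.

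In the case of equality $\omega'\in\ker Q_V$, and the corner values give $\omega'=\sum\pm\omega_\cB$. If there are at most two blocks, every choice of signs is produced by reversing the normal and by an isometry which is $\pm1$ on each orthogonal summand of $\R^4$. For $c_{12}=c_{34}=0$ there are four blocks. The Pl\"ucker relation $\omega'_{12}\omega'_{34}-\omega'_{13}\omega'_{24}+\omega'_{14}\omega'_{23}=0$ then forces the product of the four signs to be $1$, and these eight choices arise in the same way. The isometries used commute with $\Gamma$. So up to congruence $\omega'=\omega$, and $h$ is a conformal parallel surface of $f=f_{c,\tau}$. By \eqref{parallel}, either $h=\pm f$ or the metric of $h$ is a constant multiple of $e^{-2\sigma}|dw|^2$. The latter has the angle $\pi-\theta\ne\theta$ at $0$, so $h=\pm f$.

If $\Sigma$ is minimal, Lemma \ref{first} applied to $h$ gives
\[\Area(h)\le\Area(f)\le W(f)\le W(h)=\Area(h).\]
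So $f$ is minimal, $\tau=\tau_0$, and equality holds.
\end{proof}

\subsection{The Lawson surfaces}
Let $g\ge2$, $k=g+1$ and $\Gamma=[2,k,2]$. This group has order $8k$ and is the group of symmetries of $\xi_{g,1}$ which preserve each of its two sides, see \cite{KW2}. It corresponds to the time $\rho=\frac{g-1}{2g+2}$.

\begin{Lem}\label{top}
Every smooth closed connected embedded $\Gamma$-invariant surface $\Sigma$ of genus $g$ is quadrilateral, possibly after exchanging $n_1$ and $n_4$.
\end{Lem}
\begin{proof}
If $\Sigma$ is tangent to a mirror at some point, it is there an invariant graph over the mirror. It then coincides with the mirror locally, and hence globally, which is impossible. So $\Sigma$ meets all mirrors orthogonally and avoids the vertices of $T$. The surface $D=\Sigma\cap T\cong\Sigma/\Gamma$ is connected, and it meets all four faces because $\Sigma$ is connected. Suppose it has $a$ corners on $F_2\cap F_3$ and $a'$ other corners. Then $4-2k=8k\big(\chi(D)-\frac{a'}4-a\frac{k-1}{2k}\big)$, that is,
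\[2(a-1)\tfrac{k-1}k=4\chi(D)-a'-1.\]
For $a=0$ the left hand side is not an integer. So $a\ge1$, which forces $\chi(D)=1$. Thus $D$ is a disc and $a+a'\ge4$. Then the right hand side is at most $a-1$, so $a=1$ and $a'=3$. The two possible cyclic orders of the faces differ by the exchange of $F_1$ and $F_4$, which is an isometry of $T$.
\end{proof}

\begin{The}\label{lawson}
For every $g\ge2$ the $\Sigma_\tau$, $\tau\in(0,\infty)$, form a real analytic family of closed embedded CMC surfaces of genus $g$ with the following properties.
\begin{enumerate}
\item $\Sigma_1$ is the Lawson surface $\xi_{g,1}$, and no other member is minimal. The surfaces $\Sigma_\tau$ and $\Sigma_{1/\tau}$ are congruent.
\item As $\tau\to0$ or $\tau\to\infty$, $\Sigma_\tau$ converges to a doubly covered great sphere, in the sense of Lemma \ref{deg}.
\item $W(\Sigma_\tau)$ increases strictly from $\Area(\xi_{g,1})$ to $8\pi$ as $\tau$ runs from $1$ to $\infty$.
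\end{enumerate}
Every smooth closed connected embedded $\Gamma$-invariant surface $\Sigma$ of genus $g$ satisfies $W(\Sigma)\ge\Area(\xi_{g,1})$. If equality holds, or if $\Sigma$ is minimal, then $\Sigma$ is congruent to $\xi_{g,1}$.
\end{The}
\begin{proof}
By Theorem \ref{mono}, $\tau_0=1$. Lemma \ref{top} and Theorem \ref{minimizing} identify $\xi_{g,1}$ with $\Sigma_1$. Here $\hat b_4=n_4$ is orthogonal to $\hat b_3$, so $Z=F_4$, and the $8k$ copies of $Z$ cover the great sphere $n_4^\perp$ twice. The limit of the Willmore energy is $8k\theta=8\pi$. The remaining statements follow from \eqref{swap}, Lemmas \ref{deg}, \ref{closed} and \ref{top}, and Theorems \ref{mono} and \ref{minimizing}.
\end{proof}

\begin{Rem}
The quotient of $\Sigma_\tau$ by the rotation group $\Z_{g+1}$ is a sphere made of eight copies of $R$. Its four branch points can be placed at $\pm e^{\pm i\varphi}$, and $\tau\mapsto\varphi$ is a bijection from $(0,\infty)$ to $(0,\frac\pi2)$. So the $\Sigma_\tau$ realize exactly the conformal types in the conjecture of \cite{HHT}. In the experiments of \cite{HHS}, the flow from Delaunay tori which leads to the doubly covered sphere is the one called stable.
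\end{Rem}

\subsection{The Karcher--Pinkall--Sterling surfaces}
Up to \eqref{swap} there are nine further groups. The genera given by Lemma \ref{closed} are as follows.
\[\begin{array}{c|ccccccccc}
k_1k_2k_3&332&432&342&532&352&333&433&343&533\\\hline
\text{genus}&3&5&7&11&19&6&17&73&601
\end{array}\]
For each of these groups, Karcher, Pinkall and Sterling \cite{KPS} constructed an embedded minimal surface of that genus from a quadrilateral in $T$ which meets the faces orthogonally and has the angles $\frac\pi2,\frac\pi2,\frac\pi2,\frac\pi{k_2}$. Thus their surfaces are quadrilateral in our sense.

\begin{The}\label{kps}
For each of the nine groups the $\Sigma_\tau$, $\tau\in(0,\infty)$, form a real analytic family of closed embedded CMC surfaces. Its only minimal member is the Karcher--Pinkall--Sterling surface. This is the unique minimal surface, and the unique Willmore minimizer, among the quadrilateral surfaces. As $\tau\to\infty$ the family converges to the union of the spheres inscribed in the cells of the tessellation $\{k_1,k_2,k_3\}$ of $S^3$. As $\tau\to0$ it converges to the corresponding union for the dual tessellation.
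\end{The}
\begin{proof}
The cells are centred at the orbit of $\hat b_4$, and their inscribed spheres touch at the orbit of $\hat b_3$. (For $k_3=2$ the two cells are hemispheres, and the limit is a doubly covered great sphere.) The theorem follows from Lemmas \ref{deg} and \ref{closed}, Theorems \ref{mono} and \ref{minimizing}, and \eqref{swap}.
\end{proof}

\subsection{Open questions}
Theorem \ref{minimizing} proves the minimizing property conjectured in \cite{HHT} only for symmetric competitors, and we do not know whether $\Sigma_\tau$ minimizes the Willmore energy in its whole conformal class. The experiments of \cite{HHS} suggest that the flow from the necks does reach genus two when $\tau$ is large. Its Gauss maps start outside the cone $K$, so our method does not decide this. Nor does the method cover the Lawson surfaces $\xi_{m,l}$ with $m,l\ge2$, whose fundamental quadrilaterals have two acute angles.

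\begin{thebibliography}{KKMS}
\bibitem[AL]{AL} B. Andrews, H. Li, \emph{Embedded constant mean curvature tori in the three-sphere}, J. Differential Geom. 99 (2015).
\bibitem[BHS]{BHS} A. I. Bobenko, S. Heller, N. Schmitt, \emph{Constant mean curvature surfaces based on fundamental quadrilaterals}, arXiv:2102.03153.
\bibitem[Br]{Br} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. 211 (2013).
\bibitem[CHHT]{CHHT} S. Charlton, L. Heller, S. Heller, M. Traizet, \emph{Minimal surfaces and alternating multiple zetas}, arXiv:2407.07130.
\bibitem[CS]{CS} J. Choe, M. Soret, \emph{First eigenvalue of symmetric minimal surfaces in $S^3$}, Indiana Univ. Math. J. 58 (2009).
\bibitem[EM]{EM} N. Ejiri, M. Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. 1 (2008).
\bibitem[EP]{EP} J. M. Espinar, J. P\'erez, \emph{Genus two embedded minimal surfaces in $\mathbb S^3$ with dihedral symmetry}, arXiv:2511.16295.
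\bibitem[He]{He} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.
\bibitem[HH]{HH} L. Heller, S. Heller, \emph{Fuchsian DPW potentials for Lawson surfaces}, Geom. Dedicata 217 (2023).
\bibitem[HHS]{HHS} L. Heller, S. Heller, N. Schmitt, \emph{Navigating the space of symmetric CMC surfaces}, J. Differential Geom. 110 (2018), arXiv:1501.01929.
\bibitem[HHS2]{HHS2} L. Heller, S. Heller, N. Schmitt, \emph{Exploring the space of compact symmetric CMC surfaces}, arXiv:1503.07838.
\bibitem[HHT]{HHT} L. Heller, S. Heller, M. Traizet, \emph{Complete families of embedded high genus CMC surfaces in the 3-sphere}, with an appendix by S. Charlton, arXiv:2108.10214.
\bibitem[HS]{HS} S. Heller, N. Schmitt, \emph{Deformations of symmetric CMC surfaces in the 3-sphere}, arXiv:1305.4107.
\bibitem[KKMS]{KKMS} M. Karpukhin, R. Kusner, P. McGrath, D. Stern, \emph{Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.
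\bibitem[KLW]{KLW} R. Kusner, Y. L\"u, P. Wang, \emph{The Willmore problem for surfaces with symmetry}, arXiv:2410.12582.
\bibitem[KPS]{KPS} H. Karcher, U. Pinkall, I. Sterling, \emph{New minimal surfaces in $S^3$}, J. Differential Geom. 28 (1988).
\bibitem[KS]{KS} M. Karpukhin, M. B. Schulz, \emph{Index and nullity of minimal surfaces via representation theory}, arXiv:2610.03023.
\bibitem[KW1]{KW1} N. Kapouleas, D. Wiygul, \emph{The index and nullity of the Lawson surfaces $\xi_{g,1}$}, Camb. J. Math. 8 (2020).
\bibitem[KW2]{KW2} N. Kapouleas, D. Wiygul, \emph{The Lawson surfaces are determined by their symmetries and topology}, arXiv:2010.09371.
\bibitem[L]{L} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).
\bibitem[Ou]{Ou} E. M. Ouhabaz, \emph{Invariance of closed convex sets and domination criteria for semigroups}, Potential Anal. 5 (1996).
\bibitem[Ros]{Ros} A. Ros, \emph{The Willmore conjecture in the real projective space}, Math. Res. Lett. 6 (1999).
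\bibitem[Sn]{Sn} I. Ya. Sneiberg, \emph{Spectral properties of linear operators in interpolation families of Banach spaces}, Mat. Issled. 9 (1974).
\bibitem[SU]{SU} J. Sacks, K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).
\bibitem[SY]{SY} R. Schoen, S.-T. Yau, \emph{On univalent harmonic maps between surfaces}, Invent. Math. 44 (1978).
\end{thebibliography}

\end{document}
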